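\documentclass[11pt, oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage{geometry}
\usepackage[parfill]{parskip}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\Sieg}{\mathfrak S}
\newcommand{\nuG}{\nu_{\mathcal G}}
\newcommand{\bx}{\mathbf x}
\newcommand{\bg}{\mathbf g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\id}{id}
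\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\RepDT}{\Rep^\mathrm{DT}_{\alpha}(\Sigma)}
\newcommand{\mcg}{\PMod(\Sigma)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\newenvironment{proofclaim}{\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}}{\end{proof}}

\title[Equidistribution for Deroin--Tholozan representations]{Equidistribution of mapping class group orbits for Deroin--Tholozan representations}
\author{Claude}
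\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every infinite mapping class group orbit of Deroin--Tholozan representations equidistributes towards the Goldman measure along random walks. We also classify stationary measures: the ergodic ones are the Goldman measure and the uniform measures on finite orbits. Both results hold for any number of punctures and any finitely supported non-degenerate random walk. The proof combines the symplectic geometry of Dehn twists with a convexity property of entropy.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations and results}
Conjugacy classes of representations of a surface group into a Lie group form a \emph{character variety}, on which the mapping class group of the surface acts. When a component of the character variety is compact, two questions can be asked about each of its orbits. The first is to find the closure of the orbit. The second, finer, is to describe how the orbit is distributed inside its closure.

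We answer the second question for \emph{Deroin--Tholozan representations}, or \emph{DT representations}. These are representations into $\PSL_2\R$ of the fundamental group of a sphere $\Sigma$ with $n\geq 4$ punctures. Once the peripheral angles $\alpha$ are fixed, they form a closed symplectic manifold $\RepDT$ of dimension $2(n-3)$, called a \emph{DT component} (Section~\ref{sec:background}). The pure mapping class group $\mcg$ preserves its normalized symplectic volume, the \emph{Goldman measure} $\nuG$. The first question was settled by Bouilly--Faraco--Maret, who showed that every orbit is finite or dense~\cite{BFM}.

We sample orbits with random walks. A probability measure $\mu$ on $\mcg$ is called \emph{admissible} if its support is finite and the semigroup generated by the support is a finite index subgroup $\Gamma$ of $\mcg$. For instance, the support may be any finite symmetric generating set, with arbitrary weights.

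\begin{thma}[Theorem~\ref{thm:equidistribution}]\label{thmA}
Let $\mu$ be admissible and let $[\rho]\in\RepDT$ have an infinite mapping class group orbit. Then
\[
\mu^{*N}*\delta_{[\rho]}\longrightarrow\nuG\qquad\text{as } N\to\infty,
\]
uniformly for $[\rho]$ in any compact set that avoids the finite orbits. Moreover, if $g_0,g_1,\ldots$ are independent with law $\mu$, then almost surely
\[
\frac1N\sum_{i=0}^{N-1}\delta_{g_{i-1}\cdots g_0[\rho]}\longrightarrow\nuG.
\]
\end{thma}

Convergence of measures is in the weak-$*$ sense. Since $\nuG$ has full support, Theorem~\ref{thmA} strengthens the density theorem of~\cite{BFM}: an infinite orbit visits every ball with a frequency equal to the volume of the ball.

Theorem~\ref{thmA} rests on a classification of stationary measures. A probability measure $\nu$ on $\RepDT$ is \emph{$\mu$-stationary} if $\nu=\sum_g\mu(g)\,g_*\nu$, and it is \emph{ergodic} if it is extremal among such measures.

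\begin{thma}[Theorem~\ref{thm:stationary}]\label{thmB}
Let $\mu$ be admissible. An ergodic $\mu$-stationary measure on $\RepDT$ is either the Goldman measure or the uniform measure on a finite $\Gamma$-orbit. In particular, every $\mu$-stationary measure is $\Gamma$-invariant.
\end{thma}

For $n\geq 5$, this classification is stated as an open problem by Bouilly--Maret in~\cite[Section~1.1]{BM}. When $n\geq 7$ there are no finite orbits, by work of Bronstein--Maret~\cite{BrM}. In that case $\nuG$ is the only stationary measure, and $\mu^{*N}*\delta_{[\rho]}\to\nuG$ uniformly on the whole DT component.

Along the way, we show that the action on $L^2(\nuG)$ has a spectral gap (Proposition~\ref{prop:gap}) and that every admissible random walk is uniformly expanding (Proposition~\ref{prop:expansion}). We do not obtain a rate of convergence in Theorem~\ref{thmA}.

\subsection{Related results}
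Density of infinite orbits for $n=4$ goes back to Previte--Xia~\cite{PX} and Cantat--Loray~\cite{CL}. For arbitrary $n$, Maret proved that $\nuG$ is ergodic~\cite{Mar}, orbit closures were determined in~\cite{BFM}, and Bouilly--Maret classified the \emph{invariant} probability measures~\cite{BM}. As the mapping class group is not amenable, knowing the invariant measures does not determine the distribution of an individual orbit. Theorem~\ref{thmB} contains the classification of~\cite{BM}, which we do not use. We do use the density theorem of~\cite{BFM}, once, in Lemma~\ref{lem:preparation}.

The closest predecessor of Theorem~\ref{thmB} concerns $4$-punctured spheres and is due to Cantat--Dupont--Martin-Baillon~\cite{CDM}, after earlier work of Chung~\cite{Chu}. They classify stationary measures on the whole complex character variety, for random walks driven by the three Vieta involutions. That setting is two-dimensional, so the rigidity theorem of Brown--Rodriguez Hertz for surface diffeomorphisms~\cite{BRH} is available.

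Two general theories exist in higher dimension. Brown--Eskin--Filip--Rodriguez Hertz show that an ergodic stationary measure is invariant, provided that no measurable invariant subbundle has a negative sum of Lyapunov exponents~\cite{BEFR}; see also~\cite{BEFR2}. B\'enard--Zhang prove rigidity and equidistribution under gap and pinching conditions imposed at every point~\cite{BZ}. We do not know how to check such hypotheses in advance on DT components. Dehn twists control invariant subbundles over an invariant measure, but they need not be recurrent for a measure that is only stationary. Our proof uses neither theory, and uniform expansion comes out as a consequence of the invariance of stationary measures.

\subsection{Some ideas about the proof}
The main point is that $\nuG$ \emph{attracts} measures of positive dimension. Suppose that a measure $\zeta$ gives mass $O(r^\delta)$ to balls of radius $r$, and is spread almost as evenly as $\nuG$ at one very small scale. We show that, under the random walk, most of the mass of $\zeta$ becomes evenly spread at finer and finer scales (Proposition~\ref{prop:bootstrap}). During this process the walk stays statistically close to $\nuG$. So we only need to understand the derivative cocycle over $\nuG$, where Dehn twists are recurrent. Products of large powers of Dehn twists place such a measure $\zeta$ below a multiple of any non-invariant stationary measure, and this leads to a contradiction.

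To prove attraction, we measure entropy by adding a small Gaussian noise. After averaging over scales, the entropy is a convex function of the shape of the noise, and its Hessian is the squared norm of a commutator (Lemma~\ref{lem:F}). If the walk lost entropy, the direction of steepest descent of this function would give an invariant isotropic subbundle, which Dehn twists forbid. If the walk gained no entropy, the commutators would vanish. The measure would then look locally like a point mass or like Lebesgue measure, and the spectral gap excludes the second case for a measure concentrated on a set of small volume (Proposition~\ref{prop:core}).

Several ingredients are borrowed. Going from positive dimension to large dimension and then to equidistribution is the scheme of Bourgain--Furman--Lindenstrauss--Mozes~\cite{BFLM}, B\'enard--He~\cite{BH}, and~\cite{BZ}; our convexity property replaces the projection theorems used there. Averaging entropy over scales follows Hochman--Shmerkin~\cite{HS}. The derivative formulas for Gaussian noise come from information theory~\cite{PP,RPD} and also underlie Eldan's stochastic localization~\cite{Eld}. Uniqueness of the steepest direction is a classical argument, see~\cite{KLM}. Twists were used to control the derivative cocycle by Cantat--Dujardin~\cite{CD}. The passage from Theorem~\ref{thmB} to Theorem~\ref{thmA} uses Margulis functions as in~\cite{BQ,Chu}, and B\'enard's observation that aperiodicity removes Ces\`aro averages~\cite{Ben}.

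\subsection{Organization of the paper}
Section~\ref{sec:background} collects what we need about DT components. Section~\ref{sec:twists} draws the consequences of the shearing of Dehn twists. Gaussian entropy is introduced in Section~\ref{sec:entropy}, and its variation under one step of the walk is studied in Section~\ref{sec:core}. Section~\ref{sec:prelim} proves the attraction property. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:proof}.

\textit{Notation:} The letters $c,C$ denote positive constants that may change from line to line. We write $g\nu$ for $g_*\nu$, $\|\nu\|$ for total variation, $\KL$ for relative entropy, and $I(\cdot\,;\cdot)$ for mutual information. Matrices carry the Frobenius norm. Proofs of intermediate claims end with~$\lozenge$.

\section{Background on DT representations}\label{sec:background}

\subsection{Overview}
We recall the relation between Dehn twists and Hamiltonian flows (Section~\ref{sec:angle}), select a finite family of curves (Section~\ref{sec:curves}), and fix our conventions on random walks (Section~\ref{sec:walks}).

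\subsection{Angle functions and Dehn twists}\label{sec:angle}
Fix $n\geq4$ and $\alpha\in(0,2\pi)^n$ with $\sum\alpha_i>2\pi(n-1)$. Consider the conjugacy classes of representations $\pi_1\Sigma\to\PSL_2\R$ that send the loop around the $i$-th puncture to a rotation of angle $\alpha_i$. Deroin--Tholozan~\cite{DT} found a component
\[
M=\RepDT
\]
of this space which is diffeomorphic to $\CP^{n-3}$. (The components with $\sum\alpha_i<2\pi$ are equivariantly isomorphic to these.) We write $m=2(n-3)$ for its dimension and $\omega$ for the Goldman symplectic form. The facts below are reviewed in~\cite[Section~2]{BFM}.

DT representations have Zariski dense image and send every simple closed curve $a$ to an elliptic element. The rotation angle of this element is a smooth function $\vartheta_a\colon M\to(0,2\pi)$. Its Hamiltonian vector field $X_a$ is defined by $\omega(X_a,\cdot)=d\vartheta_a$, and the flow $\Phi_a^s$ of $X_a$ is $\pi$-periodic. The Dehn twist $\tau_a$ satisfies $\tau_a^k(x)=\Phi_a^{s}(x)$ with $s=k\vartheta_a(x)/2$. Differentiating, we get for $v\in T_xM$
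\begin{equation}\label{eq:shear}
D_x\tau_a^k(v)=D_x\Phi_a^{s}\Big(v+\frac k2\,d\vartheta_a(v)X_a(x)\Big).
\end{equation}
By periodicity, the derivatives of the maps $\Phi_a^s$ are bounded uniformly in $s$.

\begin{thm}[{\cite[Theorem~5.1]{BFM}}]\label{thm:BFM}
Every infinite $\mcg$-orbit in $M$ is dense.
\end{thm}

\subsection{A family of curves}\label{sec:curves}
Let $c_1,\ldots,c_n$ be geometric generators of $\pi_1\Sigma$, that is, peripheral generators with $c_1\cdots c_n=1$. For $1\leq i\leq n-3$, consider the simple closed curves
\[
b_i=(c_1\cdots c_{i+1})^{-1},\qquad d_i=(c_{i+1}c_{i+2})^{-1},\qquad e_i=(c_1\cdots c_ic_{i+2})^{-1}.
\]
Disjoint curves have Poisson commuting angle functions. So $\omega(X_{b_i},X_{b_j})=\omega(X_{b_i},X_{d_j})=0$ for $i\neq j$. The zero sets of the remaining brackets with $b_i$ are computed in action-angle coordinates in~\cite[Lemma~3.10]{BFM}. We only retain the following.

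\begin{fact}\label{fact:brackets}
For any geometric generators, the functions $\omega(X_{b_i},X_{d_i})$ and $\omega(X_{b_i},X_{e_i})$ are non-zero $\nuG$-almost everywhere.
\end{fact}

Let $\cB$ be the set of the $m$ curves $b_i,d_i$. We turn $\cB$ into a connected graph by declaring $d_i$ \emph{adjacent} to $b_i$ and to $d_{i+1}$.

\begin{lem}\label{lem:curves}
There are a finite set $\cA\supset\cB\cup\{e_1\}$ of simple closed curves and an open set $M_{\rm gen}\subset M$ of full measure with the following properties.
\begin{enumerate}
\item At every point of $M$, the vectors $X_a$, $a\in\cA$, span the tangent space.
\item At every point of $M_{\rm gen}$, the vectors $X_a$, $a\in\cB$, form a basis. Moreover, $\omega(X_a,X_{a'})\neq0$ there whenever $a,a'$ are adjacent or are distinct elements of $\{b_1,d_1,e_1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
The first part is the argument of~\cite{GX}. The group $\pi_1\Sigma$ is free on $c_1,\ldots,c_{n-1}$. The coordinate ring of its $\SL_2\C$ character variety is generated by the traces of the words $c_{i_1}\cdots c_{i_k}$ with $i_1<\cdots<i_k$, and these words are simple closed curves. A DT representation lifts to an irreducible representation into $\SL_2\C$. At such a point, the tangent space of the character variety is $H^1(\pi_1\Sigma,\mathfrak{sl}_2\C)$, which contains the tangent space of $M$. The trace of $a$ is $\pm2\cos(\vartheta_a/2)$, so the differentials of these angle functions have no common kernel.

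For the second part, we apply Fact~\ref{fact:brackets} to several systems of generators. The pair $(d_i,d_{i+1})$ is the pair $(b_1,d_1)$ of the cyclically permuted system $(c_{i+1},c_{i+2},\ldots,c_i)$. The pair $(d_1,e_1)$ is, up to conjugation, the pair $(b_1,d_1)$ of the system $(c_1c_2c_1^{-1},c_1c_3c_1^{-1},c_1,c_4,\ldots,c_n)$. So all the listed brackets are non-zero on an open set of full measure. On this set, the matrix $(\omega(X_a,X_{a'}))_{a,a'\in\cB}$ has a zero $(b,b)$-block and an invertible diagonal $(b,d)$-block, so it is invertible.
\end{proof}

\begin{cor}\label{cor:countable}
Only countably many points of $M$ have a finite orbit.
\end{cor}
\begin{proof}
Near such a point $x$, some $m$ of the functions $\vartheta_a$, $a\in\cA$, are local coordinates. Their flows do not fix $x$ and $x$ is periodic for their Dehn twists, so they take values in $\pi\Q$ at $x$. Hence $x$ is an isolated solution of one of countably many systems of equations.
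\end{proof}

\subsection{Random walks}\label{sec:walks}
Let $\mu$ be admissible, with support $S$ generating $\Gamma$. Its Markov operator is $Pf(x)=\sum_g\mu(g)f(gx)$. Since $\Gamma$ has finite index, there is $k_0\geq1$ such that $\hat\tau_a=\tau_a^{k_0}$ lies in $\Gamma$ for every $a\in\cA$. If $\nu$ is stationary, then every $g\in\Gamma$ satisfies
\begin{equation}\label{eq:domination}
g\nu\leq C_g\,\nu,
\end{equation}
because $\mu^{*k}(g)>0$ for some $k$. Replacing $\mu$ by $(\mu+\delta_{\id})/2$ does not change the stationary measures, which justifies the following.

\begin{assumption}\label{ass:lazy}
Until the end of Section~\ref{sec:positive}, we assume that $\id\in S$.
\end{assumption}

\section{Infinitesimal rigidity via Dehn twists}\label{sec:twists}

\subsection{Overview}
We use~\eqref{eq:shear} to restrict the invariant structures on the tangent bundle (Section~\ref{sec:invariant}) and to obtain a spectral gap (Section~\ref{sec:gap}). We then choose a Riemannian metric adapted to the curves of $\cA$ (Section~\ref{sec:metric}).

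\subsection{Invariant structures}\label{sec:invariant}

\begin{lem}\label{lem:invariant}
There is no $\Gamma$-invariant probability measure on the projectivized tangent bundle $\PP TM$. If $\nu$ is a $\Gamma$-invariant probability measure on $M$, then every $\nu$-measurable $\Gamma$-invariant subbundle $E\subset TM$ is symplectic almost everywhere.
\end{lem}
\begin{proof}
Fix $a\in\cA$ and any Riemannian metric. If $d\vartheta_a(v)\neq0$, then by~\eqref{eq:shear} the vector $D\hat\tau_a^k(v)$ tends to infinity while staying at bounded distance from the line $\R X_a$. Since $d\vartheta_a$ is $\tau_a$-invariant, the function $|d\vartheta_a(v)|/|v|$ tends to $0$ along every $\hat\tau_a$-orbit in $\PP TM$. By Poincar\'e recurrence, it vanishes almost everywhere for any invariant probability measure. This cannot hold for all $a\in\cA$, by Lemma~\ref{lem:curves}.

Similarly, if $d\vartheta_a$ does not vanish on $E(x)$, then the distance from $X_a$ to $E$ tends to $0$ along the $\hat\tau_a$-orbit of $x$. By recurrence, $X_a(x)\in E(x)$ for almost every such $x$. So, almost everywhere, each $X_a$ lies in $E$ or in its symplectic orthogonal $E^\omega$. Hence $E+E^\omega=TM$, which means that $E$ is symplectic.
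\end{proof}

\subsection{Spectral gap}\label{sec:gap}
The next proof is a microlocal version of Burger's argument~\cite{Bur}. Microlocal methods were applied to random diffeomorphisms, under an expansion hypothesis, by DeWitt--Dolgopyat~\cite{DD}.

\begin{prop}\label{prop:gap}
There is $\lambda\in(0,1)$ such that $\|Pf\|_2\leq\lambda\|f\|_2$ for all $f\in L^2(\nuG)$ of mean zero.
\end{prop}
\begin{proof}
We first recall why $\Gamma$ is ergodic. The set where $d\vartheta_a\neq0$ and $\vartheta_a\in\pi\Q$ is negligible, so a $\hat\tau_a$-invariant function is invariant under $\Phi_a$. A $\Gamma$-invariant function is thus annihilated, as a distribution, by every $X_a$. It is constant by Lemma~\ref{lem:curves}.

Suppose the proposition fails. Since $\id\in S$, there are unit vectors $f_j$ of mean zero with $\|f_j\circ g-f_j\|_2\to0$ for all $g\in\Gamma$. By ergodicity, $f_j\to0$ weakly. A subsequence then has a microlocal defect measure~\cite{Ger}. This is a probability measure $\hat\nu$ on the cosphere bundle such that $\langle Lf_j,f_j\rangle$ converges to the $\hat\nu$-integral of the principal symbol of $L$, for every classical pseudodifferential operator $L$ of order $0$. Conjugating $L$ by $g\in\Gamma$ does not change the limit, and transports the symbol by the cotangent lift of $g$. So $\hat\nu$ is $\Gamma$-invariant. Identifying $T^*M$ with $TM$ through $\omega$, we contradict Lemma~\ref{lem:invariant}.
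\end{proof}

In particular, $\nuG$ is the only stationary probability measure with bounded density.

\subsection{A preferred metric}\label{sec:metric}
A Riemannian metric is \emph{compatible} if it has the form $\omega(\cdot,J\cdot)$ for an almost complex structure $J$. The form $\sum_{a\in\cA}d\vartheta_a^2$ is a Riemannian metric by Lemma~\ref{lem:curves}. The polar decomposition of $\omega$ with respect to it gives a smooth almost complex structure $J$ that preserves it, and such that $q_0=\omega(\cdot,J\cdot)$ is a compatible metric. From now on, distances in $M$ refer to $q_0$. We fix $\ell\geq1$ such that all elements of $S\cup S^{-1}$ are $e^\ell$-Lipschitz.

Where $X_a\neq0$, let $A_a$ be the symmetric endomorphism of $TM$ with eigenvalue $-1$ on $X_a$, eigenvalue $1$ on $JX_a$, and $0$ on the orthogonal complement. Set $A_a=0$ where $X_a=0$. The quadratic form of $|X_a|^2A_a$ is $d\vartheta_a^2-(d\vartheta_a\circ J)^2$. Our choice of $J$ therefore gives
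\begin{equation}\label{eq:balanced}
\sum_{a\in\cA}|X_a|^2A_a=0.
\end{equation}

\begin{lem}\label{lem:commutant}
At a point of $M_{\rm gen}$, a symmetric endomorphism that commutes with all the $A_a$ is scalar.
\end{lem}
\begin{proof}
For $a\in\cB\cup\{e_1\}$, the vectors $X_a$ and $JX_a$ are eigenvectors, say with eigenvalues $v_a$ and $v_a'$. If $\omega(X_a,X_{a'})\neq0$, then $JX_a$ is not orthogonal to $X_{a'}$, so $v_a'=v_{a'}$. Going around the triangle $b_1,d_1,e_1$ gives $v_{b_1}=v'_{b_1}$. As $\cB$ is connected, all the $v_a$ with $a\in\cB$ are equal, and the corresponding $X_a$ form a basis.
\end{proof}

\section{Entropy via Gaussian noise}\label{sec:entropy}

\subsection{Overview}
We define the entropy of a measure on $\R^m$ with respect to an inner product (Section~\ref{sec:derivatives}) and show that its average over scales is almost convex (Section~\ref{sec:scales}). We then study the degenerate case (Section~\ref{sec:scalar}) and return to $M$ (Section~\ref{sec:onM}).

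\subsection{Definition and derivatives}\label{sec:derivatives}
We identify inner products on $\R^m$ with positive definite matrices. They form a symmetric space of non-positive curvature, whose geodesics through $\Id$ are the curves $u\mapsto e^{uA}$ with $A$ symmetric.

Let $\zeta$ be a compactly supported probability measure on $\R^m$. Let $x$ have law $\zeta$ and let $Z$ be an independent standard Gaussian vector. For an inner product $Q$, set
\[
\cH(\zeta,Q)=I\big(x\,;\,x+Q^{-1/2}Z\big).
\]
A linear change of coordinates reduces any $Q$ to $\Id$. In that case we write $Y=x+Z$, we denote by $p$ the density of $Y$, and we consider the random matrix
\[
V=\Cov(x\mid Y)=\Cov(Z\mid Y)=\Id+\nabla^2\log p(Y).
\]
Note that $V\geq0$ and $\E V\leq\Id$. Each ratio $(\partial^\beta p/p)(Y)$ is the conditional expectation of a polynomial in $Z$. So all its moments are bounded independently of $\zeta$, and the same holds for the derivatives of $\log p$ at $Y$.

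\begin{fact}[\cite{PP,RPD}]\label{fact:derivatives}
The first two differentials of $Q\mapsto\cH(\zeta,Q)$ at $\Id$ are
\[
B\mapsto\tfrac12\,\E\Tr(BV)\qquad\text{and}\qquad (B,B')\mapsto-\tfrac12\,\E\Tr(BVB'V).
\]
\end{fact}

In particular, $\cH(\zeta,\cdot)$ is Lipschitz on the symmetric space, uniformly in $\zeta$. Its third differential at $\Id$ is uniformly bounded too. Indeed, up to a function of $Q$ alone, $\cH(\zeta,Q)$ is the differential entropy of $x+Q^{-1/2}Z$. By the heat equation, each derivative of this entropy with respect to $Q^{-1}$ is the expectation of a polynomial in the ratios $(\partial^\beta p/p)(Y)$.

We also need the entropic Kneser--Poulsen theorem of Aishwarya--Li.

\begin{fact}[\cite{AL}]\label{fact:KP}
If $f$ is a $1$-Lipschitz map from the support of $\zeta$ to a Euclidean space, then $\cH(f_*\zeta,\Id)\leq\cH(\zeta,\Id)$.
\end{fact}

\subsection{Averaging over scales}\label{sec:scales}
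Fix a \emph{window} $[t,t+T]$ with $T\geq1$, and write $\langle\cdot\rangle$ for the average over $s$ in this window. Let $V_s$ be the matrix $V$ of the measure $\zeta$ dilated by $e^s$. Fact~\ref{fact:derivatives} gives $\partial_s\cH(\zeta,e^{2s}\Id)=\E\Tr V_s$ and $\partial_s\E V_s=2\,\E[V_s-V_s^2]$. Since $\E V_s$ is bounded,
\begin{equation}\label{eq:idempotent}
\big\langle\E[V_s-V_s^2]\big\rangle=O(1/T).
\end{equation}
Define
\[
F_\zeta(Q)=\big\langle\cH(\zeta,e^{2s}Q)-\cH(\zeta,e^{2s}\Id)\big\rangle.
\]

\begin{lem}\label{lem:F}
The following estimates are uniform in the measures and in the window.
\begin{enumerate}
\item The function $F_\zeta$ is Lipschitz, and its second derivative along unit speed geodesics is at least $-O(1/T)$.
\item There is a linear form $L_\zeta$ such that, for $\|A\|\leq2$ and $|u|\leq1$,
\[
F_\zeta(e^{uA})=uL_\zeta(A)+\frac{u^2}8\big\langle\E\|AV_s-V_sA\|^2\big\rangle+O\big(1/T+|u|^3\big).
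\]
\item If $\zeta=\sum w_k\zeta_k$ is a convex combination with a bounded number of terms, then $F_\zeta=\sum w_kF_{\zeta_k}+O(1/T)$ on bounded sets.
\item If $\zeta,\zeta'$ admit a coupling with $|x-x'|\leq\eps e^{-t-T}$ and $\eps$ is small, then $F_\zeta=F_{\zeta'}+O(\eps)$ on bounded sets.
\end{enumerate}
\end{lem}
\begin{proof}
By Fact~\ref{fact:derivatives}, the second derivative of $u\mapsto\cH(\zeta,e^{2s}e^{uA})$ at $0$ is
\[
\tfrac12\E\Tr(A^2V_s)-\tfrac12\E\Tr(AV_sAV_s)=\tfrac14\E\|AV_s-V_sA\|^2+\tfrac12\Tr\big(A^2\,\E[V_s-V_s^2]\big).
\]
With~\eqref{eq:idempotent} and the bound on third derivatives, this gives (2). It also gives (1), after a linear change of coordinates.

For (3), first draw $k$ with probability $w_k$ and then draw $x$ with law $\zeta_k$. By the chain rule, the function $R(Q)=\cH(\zeta,Q)-\sum w_k\cH(\zeta_k,Q)$ equals $I(k\,;x+Q^{-1/2}Z)$. It is bounded and non-decreasing in $Q$. If $e^{-2C}\Id\leq Q\leq e^{2C}\Id$, then $R(e^{2s}Q)$ lies between $R(e^{2(s-C)}\Id)$ and $R(e^{2(s+C)}\Id)$. So $\langle R(e^{2s}Q)-R(e^{2s}\Id)\rangle=O(C/T)$.

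For (4), it suffices to show that $|x-x'|\leq\eps\leq1/2$ implies $\cH(\zeta',\Id)\leq\cH(\zeta,\Id)+O(\eps)$. Write $x'+Z=Y_1+Y_2$, with $Y_1=x+\sqrt{1-\eps}\,Z_1$ and $Y_2=x'-x+\sqrt\eps\,Z_2$ for independent Gaussian vectors $Z_1,Z_2$. Then
\[
\cH(\zeta',\Id)\leq I(x\,;Y_1)+I(x'-x\,;Y_2)\leq\cH(\zeta,\Id)+O(\eps)+\eps/2.\qedhere
\]
\end{proof}

\subsection{Scalar covariance}\label{sec:scalar}
The shape of $\zeta$ near a point $y$ is recorded by the function
\[
\psi_y(w)=\log p(y+w)-\log p(y).
\]

\begin{lem}\label{lem:scalar}
Let $m\geq2$ and let $\zeta_j$ be a sequence of random compactly supported probability measures on $\R^m$. Define $Y_j,p_j,V_j$ conditionally on $\zeta_j$. Assume that the traceless part of $V_j$ tends to $0$ in probability and that $\E\Tr(V_j-V_j^2)\to0$. Then, along a subsequence, $\psi_{Y_j}$ converges in law in $C^\infty(\R^m)$ to a random function $\psi$, and
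\[
\E\Tr V_j\longrightarrow m\,\PP(\psi\equiv0).
\]
\end{lem}
\begin{proof}
Shifting the Gaussian vector and applying the Cauchy--Schwarz inequality, we find that every function $h\geq0$ satisfies
\begin{equation}\label{eq:shift}
\E\,h(\zeta_j,Y_j+w)\leq e^{|w|^2/2}\big(\E\,h(\zeta_j,Y_j)^2\big)^{1/2}.
\end{equation}
So all derivatives of $\psi_{Y_j}$ are bounded in mean, locally uniformly in $w$. Tightness follows from the Sobolev inequalities. Let $\psi$ be a limit in law.

By~\eqref{eq:shift} again, $\nabla^2\psi(w)=-\varkappa(w)\Id$ for a scalar function $\varkappa$. For $l\neq k$ we have $\partial_k\varkappa=-\partial_l(\partial_k\partial_l\psi)=0$. So $\varkappa$ is a random constant and $\psi(w)=b\cdot w-\varkappa|w|^2/2$ for a random vector $b$. The moment bounds allow us to pass to the limit in expectations. As $V_j$ converges in law to $(1-\varkappa)\Id$, we get $\varkappa\leq1$ and $\E[\varkappa(1-\varkappa)]=0$.

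Let $\varkappa_j=-\frac1m\Delta\log p_j$ and $\varphi\in C^1_c(\R)$. The divergence of $\varphi(\varkappa_j)\nabla p_j$ has integral zero, that is,
\[
\E\Big[\varphi(\varkappa_j)\big(|\nabla\log p_j|^2-m\varkappa_j\big)+\varphi'(\varkappa_j)\,\nabla\varkappa_j\cdot\nabla\log p_j\Big]=0,
\]
where all functions are evaluated at $Y_j$. In the limit, $\E[\,|b|^2\mid\varkappa\,]=m\varkappa$. Hence $\varkappa\geq0$, which forces $\varkappa\in\{0,1\}$. Moreover $b=0$ when $\varkappa=0$. Therefore $\E\Tr V_j\to m\,\PP(\varkappa=0)=m\,\PP(\psi\equiv0)$.
\end{proof}

The event $\psi\equiv0$ means that the measure looks like Lebesgue measure.

\begin{lem}\label{lem:Lebesgue}
Let $\zeta_j$ and $y_j$ be deterministic. If $\psi_{y_j}\to0$ pointwise, then $\zeta_j(y_j+\cdot)/p_j(y_j)$ converges vaguely to Lebesgue measure.
\end{lem}
\begin{proof}
Multiply this measure by the standard Gaussian density. The result is a probability measure with Laplace transform $\exp(\psi_{y_j}(w)+|w|^2/2)$, so it converges to the standard Gaussian law.
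\end{proof}

\subsection{Entropy on the DT component}\label{sec:onM}
By Nash's theorem, every smooth metric on $M$ is induced by a smooth embedding into a Euclidean space. Fix such an embedding $\iota$ for $q_0$. For a probability measure $\eta$ on $M$, set
\[
\cH_s(\eta)=\cH(\iota_*\eta,e^{2s}\Id).
\]
This is a non-decreasing, uniformly Lipschitz function of $s$. Let $\cP_s$ be the Voronoi partition of a maximal $e^{-s}$-separated subset of $M$, and let $H_s(\eta)$ be the Shannon entropy of $\eta$ with respect to $\cP_s$. For $s\geq0$,
\begin{equation}\label{eq:compare}
\cH_s(\eta)=H_s(\eta)+O(1)\leq ms+O(1).
\end{equation}
Indeed, let $Y=\iota(x)+e^{-s}Z$. Given the cell of $x$, the information between $x$ and $Y$ is bounded, because cells have diameter $O(e^{-s})$. Given $Y$ and $\lceil|Z|\rceil$, there are $O((1+|Z|)^m)$ possible cells, so the entropy of the cell given $Y$ is bounded as well.

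\section{Entropy production in one step}\label{sec:core}

\subsection{Overview}
We show that, near $\nuG$, a step of the walk does not lose entropy, and we describe the case where it gains none. A sequence of probability measures $\eta_j$ is \emph{thin at the scales $t_j$} if there are sets of $\eta_j$-measure tending to $1$ whose $e^{-t_j}$-neighborhoods have $\nuG$-measure tending to $0$.

\begin{prop}\label{prop:core}
Let $(\bx_j,\bg_j)$ be random elements of $M\times S$. Let $\eta_j$ and $\eta_j'$ be the laws of $\bx_j$ and $\bg_j\bx_j$, and assume that
\begin{equation}\label{eq:hyp}
\eta_j\to\nuG,\qquad\|\eta_j'-\eta_j\|\to0,\qquad\KL\big(\law(\bx_j,\bg_j)\,\big|\,\eta_j\otimes\mu\big)\to0.
\end{equation}
Take windows $[t_j,t_j+T_j]$ with $t_j,T_j\to\infty$, and set $G_j=\langle\cH_s(\eta_j')-\cH_s(\eta_j)\rangle$.
\begin{enumerate}
\item We have $\liminf G_j\geq0$.
\item If $G_j\to0$ and $(\eta_j)$ is thin at the scales $t_j$, then $\cH_{t_j+T_j}(\eta_j)-\cH_{t_j}(\eta_j)=o(T_j)$.
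\end{enumerate}
\end{prop}

The proof occupies Sections~\ref{sec:local}--\ref{sec:flat}. We may pass to subsequences freely, and we mostly omit the index $j$. For $g\in S$, let $\eta_g$ be the law of $\bx$ given $\bg=g$. By Pinsker's inequality,
\begin{equation}\label{eq:pinsker}
\PP(\bg=g)\to\mu(g),\qquad\|\eta_g-\eta\|\to0,\qquad\|\mu*\eta-\eta\|\to0.
\end{equation}

\subsection{A field of convex functions}\label{sec:local}
The complement $M^\circ$ of a hyperplane in $M\cong\CP^{n-3}$ is contractible and has full measure. Fix a smooth unitary frame for $(q_0,J)$ over $M^\circ$. It identifies each tangent space with $\R^m$. The compatible inner products then form the Siegel space $\Sieg$, a totally geodesic subspace of the space of inner products. Its geodesics through $\Id$ are the curves $e^{uA}$ with $A$ symmetric and $AJ=-JA$.

Let $\zeta$ stand for any of $\eta$, $\eta_g$, $g\eta$ with $g\in S$. All these sequences converge to $\nuG$. Choose finite partitions $\cU=\cU_j$ of $M$ into cells of positive measure and negligible boundary, with mesh tending to $0$. Let $\partial_j$ be the $e^{-t/2}$-neighborhood of the union of the boundaries. If the partitions are refined slowly enough, then
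\begin{equation}\label{eq:slow}
|\cU|\leq t,\qquad\max_{U\in\cU}\Big|\frac{\zeta(U)}{\nuG(U)}-1\Big|\to0,\qquad\zeta(\partial_j)\log|\cU|\to0.
\end{equation}
Pick $o_U\in U\cap M^\circ$ and use $\exp_{o_U}^{-1}\colon U\to\R^m$ as a chart. Let $\zeta^U$ be the normalized restriction of $\zeta$ to $U$, read in this chart.

\begin{claim}\label{claim:local}
Let $\phi$ be a fixed smooth embedding of $M$ into a Euclidean space, and let $q$ be the induced metric. Uniformly in $s\geq t$,
\[
\cH(\phi_*\zeta,e^{2s}\Id)=H(\zeta,\cU)+\sum_U\zeta(U)\,\cH\big(\zeta^U,e^{2s}q(o_U)\big)+o(1).
\]
\end{claim}
\begin{proofclaim}
Let $x$ have law $\zeta$, let $U$ be its cell, and let $Y=\phi(x)+e^{-s}Z$. Then $I(x\,;Y)=H(U)-H(U\mid Y)+I(x\,;Y\mid U)$. The cell can be recovered from $Y$ unless $x\in\partial_j$ or $|Z|\geq ce^{t/2}$. So $H(U\mid Y)\to0$ by~\eqref{eq:slow} and Fano's inequality. In each chart, $\phi$ is $(1+o(1))$-bi-Lipschitz for the inner product $q(o_U)$. Fact~\ref{fact:KP} and the Lipschitz dependence on $s$ identify $I(x\,;Y\mid U)$ with the sum in the statement, up to $o(1)$.
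\end{proofclaim}

For a smooth compatible metric $q$ and any probability measure $\xi$ on $M$, put
\[
\cF_j(\xi,q)=\sum_U\xi(U)\,F_{\xi^U}(q(o_U)).
\]
For fixed $q$ this is bounded, and affine in $\xi$ up to $O(1/T)$ by Lemma~\ref{lem:F}(3). In particular, it changes by $o(1)$ when $\xi$ changes by $o(1)$ in total variation. Apply Claim~\ref{claim:local} to $\iota$, to an embedding $\phi$ inducing $q$, and to $\iota\circ g$ and $\phi\circ g$. For $g\in S$, we obtain
\begin{align}
\big\langle\cH_s(g\eta_g)-\cH_s(\eta_g)\big\rangle&=\cF_j(\eta,g^*q_0)+o(1),\label{eq:step}\\
\cF_j(g\eta,q)&=\cF_j(\eta,g^*q)-\cF_j(\eta,g^*q_0)+o(1).\label{eq:cocycle}
\end{align}

For $x\in U$, let $F_{j,x}$ be the restriction of $F_{\eta^U}$ to $\Sieg$. Along a subsequence, $x\mapsto F_{j,x}(Q)$ converges weak-$*$ in $L^\infty(\nuG)$ for every $Q$ in a countable dense set closed under midpoints. By Lemma~\ref{lem:F}(1), the limit extends to a measurable field $(F_x)$ of convex, uniformly Lipschitz functions on $\Sieg$ with $F_x(\Id)=0$. Approximating by simple functions, we see that $F_{j,x}(q(x))\to F_x(q(x))$ weak-$*$ for every bounded measurable map $q\colon M\to\Sieg$. So, for smooth compatible $q$,
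\[
\cF_j(\eta,q)\longrightarrow\cF(q):=\int F_x(q(x))\,d\nuG(x).
\]
The group $\Gamma$ acts on such fields by $(gF)_{gx}(Q)=F_x((D_xg)^*Q)$, and the functional associated with $gF$ is $q\mapsto\cF(g^*q)$.

We shall use the following remark twice. If the functionals of two fields differ by a constant, then at almost every point the two functions on $\Sieg$ differ by a constant. To see this, take $q=e^{\varphi A}$, where $\varphi\in C_c^\infty(M^\circ,[0,1])$ approximates an indicator function.

\subsection{No loss of entropy}
Set $\chi=\sum_g\mu(g)\cF(g^*q_0)$. From~\eqref{eq:pinsker} and~\eqref{eq:cocycle} we get
\begin{equation}\label{eq:harmonic}
\sum_g\mu(g)\cF(g^*q)=\cF(q)+\chi\qquad\text{for all } q.
\end{equation}
So $F_x$ and $\sum_g\mu(g)(gF)_x$ differ by a constant for almost every $x$.

\begin{claim}\label{claim:chi}
We have $\chi\geq0$.
\end{claim}
\begin{proofclaim}
For a convex Lipschitz function $f$ on $\Sieg$, define
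\[
\sigma(f)=\limsup_{R\to\infty}\frac1R\max_{B(\Id,R)}\big(f(\Id)-f\big)\geq0.
\]
This number does not depend on the base point. The asymptotic slope of $f$ along a unit speed ray only depends on the endpoint of the ray, and it is at least $-\sigma(f)$.

If $\sigma(f)>0$, then exactly one endpoint has slope $-\sigma(f)$. For existence, take a limit of segments from $\Id$ to points that realize the maximum, and use convexity. For uniqueness, take two such rays from $\Id$, making an angle $\theta>0$. At their points of parameter $u$, and thus at the midpoint of these points, $f\leq f(\Id)-\sigma(f)u$. By non-positive curvature the midpoint lies within $u\cos(\theta/2)$ of $\Id$. This contradicts the definition of $\sigma(f)$.

Now let $\sigma(x)=\sigma(F_x)$. We have $\sigma(x)\leq\sum_g\mu(g)\sigma(g^{-1}x)$ and both sides have the same integral. So they are equal, and $\sigma$ is constant by Proposition~\ref{prop:gap}. Suppose that $\sigma>0$. In the steepest direction of $F_x$, the slopes of the functions $(gF)_x$ are at least $-\sigma$ and have average $-\sigma$. So this direction is the steepest for each $(gF)_x$, and the field of steepest directions is $\Gamma$-invariant. It is measurable by uniqueness.

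The endpoint of a ray $e^{uA}$ determines the space of vectors whose length tends to $0$ along the ray. This space is the sum of the negative eigenspaces of $A$. It is non-zero and isotropic, because $AJ=-JA$. We have produced an invariant isotropic subbundle, contrary to Lemma~\ref{lem:invariant}. Hence $\sigma=0$.

Iterating~\eqref{eq:harmonic} gives $k\chi=\sum_g\mu^{*k}(g)\cF(g^*q_0)$. All the metrics in this sum are pointwise within $O(k)$ of $q_0$. Since $\sigma=0$, dominated convergence gives $k\chi\geq-o(k)$.
\end{proofclaim}

Let $Y_s=\iota(\bx)+e^{-s}Z$ and $Y'_s=\iota(\bg\bx)+e^{-s}Z$. The chain rule gives
\begin{align*}
\cH_s(\eta)&=\sum_g\PP(\bg=g)\,\cH_s(\eta_g)+I(\bg\,;Y_s),\\
\cH_s(\eta')&=\sum_g\PP(\bg=g)\,\cH_s(g\eta_g)+I(\bg\,;Y_s').
\end{align*}
By~\eqref{eq:hyp}, $I(\bg\,;Y_s)\leq I(\bg\,;\bx)\to0$. Together with~\eqref{eq:step}, this yields
\begin{equation}\label{eq:gain}
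G_j=\chi+\big\langle I(\bg\,;Y_s')\big\rangle+o(1).
\end{equation}
Part (1) of Proposition~\ref{prop:core} now follows from Claim~\ref{claim:chi}.

\subsection{The case of equality}
From now on we assume that $G_j\to0$ and that $(\eta_j)$ is thin at the scales $t_j$.

\begin{claim}\label{claim:coupling}
After shortening $T$ by $o(T)$, the following holds for every $g\in\Gamma$. The measures $\eta$ and $g\eta$ admit couplings $(x,x')$ with $e^{t+T}\dist(x,x')\to0$ in probability. Moreover, $(gF)_x-F_x$ is a constant function for almost every $x$.
\end{claim}
\begin{proofclaim}
By~\eqref{eq:gain} and Claim~\ref{claim:chi}, $\langle I(\bg\,;Y_s')\rangle\to0$. The integrand is non-decreasing in $s$. So there are $\beta_j\to0$ with $\beta_jT\to\infty$ such that $I(\bg\,;Y'_{s})\to0$ at $s=t+(1-\beta_j)T$. At this scale, the laws of $Y'_s$ given $\bg=g$ and given $\bg=\id$ can be coupled to agree with probability $1-o(1)$. By~\eqref{eq:pinsker}, we get a coupling of $\eta$ and $g\eta$ for which $e^s\dist(x,x')$ is bounded in probability.

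Replace $T$ by $(1-2\beta_j)T$. This affects neither the limit field $F$ nor the conclusion we want to prove. The first assertion now holds for $g\in S$, and it extends to products by composing couplings.

For $g\in S$, the coupled points lie in the same cell of $\cU$ with probability $1-o(1)$. So Lemma~\ref{lem:F}(3)--(4) gives $\cF_j(g\eta,q)-\cF_j(\eta,q)\to0$. By~\eqref{eq:cocycle}, $\cF(g^*q)-\cF(q)$ does not depend on $q$. This proves the second assertion for $S$, and hence for $\Gamma$.
\end{proofclaim}

\begin{claim}\label{claim:twist}
For $a\in\cA$ and $u>0$, we have $F_x(e^{uA_a(x)})\leq0$ almost everywhere.
\end{claim}
\begin{proofclaim}
Let $h_k(x)=F_x\big(((\hat\tau_a^k)^*q_0)(x)\big)$. By Claim~\ref{claim:coupling}, $h_k$ is the $k$-th Birkhoff sum of $h_1$ under $\hat\tau_a$. By~\eqref{eq:shear}, $|h_k|\leq C\log k$ for $k\geq2$. The set $\Omega=\{\liminf h_k/\log k>0\}$ is $\hat\tau_a$-invariant, so $\int_\Omega h_k=k\int_\Omega h_1$. This is $O(\log k)$, so it is zero. By Fatou's lemma, $\Omega$ is negligible.

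Suppose that $X_a(x)\neq0$. Use orthonormal coordinates whose first two axes are directed by $X_a$ and $JX_a$. By~\eqref{eq:shear}, $(\hat\tau_a^k)^*q_0$ is at bounded distance from the form
\[
(z_1+\varsigma kz_2)^2+z_2^2+\cdots+z_m^2,\qquad\varsigma=k_0|X_a|^2/2.
\]
This form equals $e^{u_kB_k}$ with $u_k\sim2\log k$ and $B_k\to A_a(x)$. By convexity,
\[
\liminf_k\frac{h_k(x)}{2\log k}\geq\lim_k\frac{F_x(e^{uB_k})}u=\frac{F_x(e^{uA_a(x)})}u.
\]
The left side is non-positive outside $\Omega$. Where $X_a=0$ there is nothing to prove.
\end{proofclaim}

Choose a cell $U$ with probability $\eta(U)$, choose $s$ uniformly in the window, and dilate $\eta^U$ by $e^s$. This defines a random measure $\zeta_j$ on $\R^m$. Let $V_{U,s}$ be its matrix $V$.

\begin{claim}\label{claim:scalar}
The sequence $\zeta_j$ satisfies the hypotheses of Lemma~\ref{lem:scalar}.
\end{claim}
\begin{proofclaim}
The second hypothesis is~\eqref{eq:idempotent}. For the first, expand $\sum_a|X_a|^2F_{j,x}(e^{uA_a(x)})$ using Lemma~\ref{lem:F}(2). The linear terms cancel by~\eqref{eq:balanced}. Integrate over $M$ and use Claim~\ref{claim:twist}. Writing $U(x)$ for the cell of $x$, we get
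\[
\limsup_j\int\sum_{a\in\cA}|X_a|^2\,\big\langle\E\|A_a(x)V_{U(x),s}-V_{U(x),s}A_a(x)\|^2\big\rangle\,d\nuG(x)\leq O(u).
\]
As $u>0$ is arbitrary, the integral tends to $0$. By Lemma~\ref{lem:commutant}, on each compact subset of $M_{\rm gen}$ the quadratic form $V\mapsto\sum_a|X_a|^2\|A_aV-VA_a\|^2$ dominates a multiple of the squared norm of the traceless part of $V$. These compact sets have measure arbitrarily close to $1$. We conclude with~\eqref{eq:slow}.
\end{proofclaim}

\subsection{Finishing the proof of Proposition~\ref{prop:core}}\label{sec:flat}
Let $\psi$ be given by Lemma~\ref{lem:scalar}. By Claim~\ref{claim:local},
\[
\frac{\cH_{t+T}(\eta)-\cH_t(\eta)}T=\sum_U\eta(U)\big\langle\E\Tr V_{U,s}\big\rangle+o(1)\longrightarrow m\,\PP(\psi\equiv0).
\]
It remains to prove the following.

\begin{claim}
We have $\PP(\psi\equiv0)=0$.
\end{claim}
\begin{proofclaim}
Suppose not. Then there are $c>0$, numbers $\eps_j\to0$, and a scale $s=s_j$ in each window, with the following property. Conditionally on this scale, with probability at least $c$, we have $|\psi_Y|<\eps_j$ on the ball of radius $1/\eps_j$. Put $r=e^{-s}$ and
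\[
f(z)=r^{-m}\eta(B(z,r)),\qquad\text{so that }\int f\,d\nuG\leq C.
\]
Let $W\subset M$ be the set of points $z=\exp_{o_U}(ry)\in U$ that are at distance at least $e^{-t/2}/2$ from the boundary of $U$, and such that $\psi_y$ satisfies the bound above. By~\eqref{eq:slow}, the conditions on the position of $z$ only remove an event of probability $o(1)$.

Apply Lemma~\ref{lem:Lebesgue}. Uniformly for $z\in W$, the measure $\eta$ magnified by $1/r$ around $z$ is asymptotic to $\eta(U)p(y)$ times Lebesgue measure. This has two consequences. First, $f(z)$ is comparable to $r^{-m}\eta(U)p(y)$ on $W$, so
\begin{equation}\label{eq:massW}
\int_Wf\,d\nuG\geq c.
\end{equation}
Second, fix $g\in\Gamma$. After magnification, $g^{-1}B(gz,r)$ is asymptotic to an ellipsoid of bounded shape, which has the volume of the unit ball. So $(g\eta)(B(gz,r))=(1+o(1))\,\eta(B(z,r))$ on $W$. The coupling of Claim~\ref{claim:coupling} shows that $z\mapsto r^{-m}(g\eta)(B(z,r))$ is within $o(1)$ of $f$ in $L^1(\nuG)$. Therefore
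\begin{equation}\label{eq:almostinv}
\int_W|f\circ g-f|\,d\nuG\to0.
\end{equation}
Finally, since $\eta$ is thin and $r\leq e^{-t}$, we have $\int_{\{f<2^{l_0}\}}f\,d\nuG\to0$ for each fixed $l_0$.

Let $E_l=\{2^l\leq f<2^{l+1}\}$ and $E_l'=E_{l-1}\cup E_l\cup E_{l+1}$. If $z\in E_l$ and $gz\notin E_l'$, then $|f(gz)-f(z)|\geq f(z)/2$. Fix $k$ and $l_0$. By~\eqref{eq:massW}, \eqref{eq:almostinv}, and Proposition~\ref{prop:gap},
\begin{align*}
c-o(1)&\leq\sum_{l\geq l_0}2^{l+1}\int_{E_l}P^k\mathbf 1_{E_l'}\,d\nuG\\
&\leq\sum_{l\geq l_0}2^{l+1}\nuG(E_l')\big(\nuG(E_l)+\lambda^k\big)\leq C\big(2^{-l_0}+\lambda^k\big).
\end{align*}
The constants $c$ and $C$ do not depend on $k$ and $l_0$. Taking both large gives a contradiction.
\end{proofclaim}

This completes the proof of Proposition~\ref{prop:core}.\qed

\section{Equidistribution of infinite orbits: preliminaries}\label{sec:prelim}

\subsection{Overview}
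We apply Proposition~\ref{prop:core} along trajectories (Section~\ref{sec:paths}). We then show that an evenly spread measure remains so for a long time (Section~\ref{sec:persistence}), and that it becomes evenly spread at a finer scale (Section~\ref{sec:bootstrap}). To get exponentially small errors from entropy estimates, we allow the walk to be conditioned on events of subexponentially small probability.

\subsection{Entropy along trajectories}\label{sec:paths}
A \emph{path} of length $N$ is a random element $(x_0,g_0,\ldots,g_{N-1})$ of $M\times S^N$. We set $x_{i+1}=g_ix_i$, and we write $H_s(x_i)$ and $\cH_s(x_i)$ for the entropies of the law of $x_i$. Each cell of $x_i$ is compatible with boundedly many cells of $x_{i+1}$, and conversely. So there is a constant $C_0$ with
\begin{equation}\label{eq:trivial}
|H_s(x_{i+1})-H_s(x_i)|\leq C_0.
\end{equation}

\begin{defn}
A sequence of paths of lengths $N=N_j\to\infty$ is \emph{tame} if their laws are at most $e^{o(N)}\zeta_j\otimes\mu^{\otimes N}$ for some probability measures $\zeta_j$. It is \emph{equidistributed} if the average law $\eta_j=\frac1N\sum_{i<N}\law(x_i)$ converges to $\nuG$.
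\end{defn}

Given a tame sequence, let $(\bx,\bg)=(x_i,g_i)$ for a uniformly random $i<N$. The chain rule and the convexity of relative entropy give
\[
\KL\big(\law(\bx,\bg)\,\big|\,\eta\otimes\mu\big)\leq\frac1N\sum_{i<N}\KL\big(\law(x_i,g_i)\,\big|\,\law(x_i)\otimes\mu\big)=o(1).
\]
Also $\eta'-\eta=(\law(x_N)-\law(x_0))/N$. So the last two conditions of~\eqref{eq:hyp} hold, and every limit of $\eta_j$ is stationary. The measures $\eta$ and $\eta'$ share a component of weight $1-1/N$, so the chain rule also gives
\begin{equation}\label{eq:telescope}
\cH_s(\eta')-\cH_s(\eta)=\frac{\cH_s(x_N)-\cH_s(x_0)+O(\log N)}N.
\end{equation}

A tame equidistributed sequence remains so if we restrict it to time intervals of length at least $cN$, or condition it on events of probability at least $c$. Indeed, tameness is clear, and a limit of the new average laws is stationary with bounded density.

\begin{lem}\label{lem:monotone}
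For a tame equidistributed sequence and any $t=t_j\to\infty$, we have $H_t(x_{i'})\geq H_t(x_i)-o(N)$, uniformly in $0\leq i\leq i'\leq N$.
\end{lem}
\begin{proof}
It suffices to treat sequences of pairs with $i'-i=o(N)$ or with $i'-i\geq cN$. In the first case, use~\eqref{eq:trivial}. In the second case, we may assume that $i=0$ and $i'=N$. Apply Proposition~\ref{prop:core}(1) with $T=\sqrt N$. By~\eqref{eq:compare} and~\eqref{eq:telescope}, $NG_j=H_t(x_N)-H_t(x_0)+O(\sqrt N)$.
\end{proof}

The next lemma says that entropy stored at a fine scale eventually fills a coarser one.

\begin{lem}\label{lem:transfer}
For every $R>1$ there is an integer $K\geq1$ with the following property. Let $t=t_j\to\infty$, and consider a tame equidistributed sequence of paths of lengths $N=\lceil Kt\rceil$ with $H_{Rt}(x_0)\geq(m+1)t$. Then there is no $\eps>0$ such that, for all $j$, the law of $x_N$ is carried by at most $e^{(m-\eps)t}$ cells of $\cP_t$.
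\end{lem}
\begin{proof}
Suppose that there is a counterexample for every $K$. First fix $K$, together with its counterexample and its $\eps$.

We check that the average laws $\eta$ are thin at the scales $t$. Call a cell of $\cP_t$ light at time $i$ if it contains $x_i$ with probability at most $e^{-(m-\eps/2)t}$. Suppose that, along a subsequence and for some $i=i_j$, the point $x_i$ lies in a light cell with probability at least $c$. After conditioning on this event, $H_t(x_i)\geq(m-\eps/2)t-O(1)$ while $H_t(x_N)\leq(m-\eps)t$. This contradicts Lemma~\ref{lem:monotone}. So $\eta$ gives mass $1-o(1)$ to a union of at most $Ne^{(m-\eps/2)t}$ cells, and it is thin.

Now use the window $[t,Rt]$. By~\eqref{eq:compare} and~\eqref{eq:telescope}, $G_j\leq mR/K+o(1)$. By Lemma~\ref{lem:monotone} and the concavity of entropy, $H_{Rt}(\eta)\geq(m+1)t-o(t)$. So, for large $j$,
\begin{equation}\label{eq:slope}
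\cH_{Rt}(\eta)-\cH_t(\eta)\geq t/2.
\end{equation}

For each $K$, pick a sufficiently late term of its counterexample. As $K\to\infty$, these terms satisfy~\eqref{eq:hyp} and~\eqref{eq:slope}, they are thin, and their gains $G$ have non-positive upper limit. The gains tend to $0$ by Proposition~\ref{prop:core}(1). Then Proposition~\ref{prop:core}(2) contradicts~\eqref{eq:slope}.
\end{proof}

\subsection{Flat measures remain equidistributed}\label{sec:persistence}
A measure $\zeta$ of mass at most $1$ is \emph{$(\eps,t)$-flat} if every cell of $\cP_t$ has measure at most $e^{-(m-\eps)t}$. For a general $\zeta$ of mass at most $1$, the cells that violate this bound are called \emph{$(\eps,t)$-heavy}. There are at most $e^{(m-\eps)t}$ of them.

Let $t=t_j\to\infty$, let $\zeta_j$ have mass at most $1$, and put $\PP_j=\zeta_j\otimes\mu^{\otimes\N}$. We call an interval $[u,u']$ \emph{mixing} if the following holds. For every continuous $\varphi$ with $\int\varphi\,d\nuG=0$ and every $\beta>0$, there is $c>0$ such that
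\[
\PP_j\Big(\Big|\sum_{i\in\mathcal I}\varphi(x_i)\Big|>\beta t\Big)\leq e^{-ct}
\]
for all large $j$ and all integer intervals $\mathcal I\subset[ut,u't]$.

The union of two overlapping mixing intervals is mixing. If $[u,u']$ is mixing and we condition $\PP_j$ on events of measure $e^{-o(t)}$, then subpaths of length at least $ct$ inside $[ut,u't]$ are tame and equidistributed.

\begin{lem}\label{lem:short}
There are $\kappa\in(0,1)$ and $B\geq1$ such that, if $0<\eps<\kappa/B$ and each $\zeta_j$ is $(\eps,t_j)$-flat, then $[B\eps,\kappa]$ is mixing.
\end{lem}
\begin{proof}
Take $\kappa=1/(2\ell)$ and $B\geq1$ with $\lambda^B\leq e^{-2}$. Let $y_0$ be distributed according to $\nuG$ inside the cell of $x_0$, and set $y_{i+1}=g_iy_i$. Then $\dist(x_i,y_i)\leq2e^{-t/2}$ for $i\leq\kappa t$, so we may work with $y_i$. The density of $y_0$ is $O(e^{\eps t})$. By Proposition~\ref{prop:gap}, the density of $y_i$ has $L^2$-norm at most $2$ when $i\geq B\eps t$ and $t$ is large.

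Let $h$ be a small real number. Writing $f=f_1+f_0$ with $f_1$ constant and $f_0$ of mean zero, we have
\[
\|e^{h\varphi}Pf\|_2^2\leq(1+Ch^2)f_1^2+C|h|\,|f_1|\,\|f_0\|_2+(1+C|h|)\lambda^2\|f_0\|_2^2\leq(1+C'h^2)\|f\|_2^2.
\]
So the integral of $\exp\big(h\sum_{i\in\mathcal I}\varphi(y_i)\big)$ is at most $2e^{C'h^2t}$. We conclude by Markov's inequality, with $|h|$ small compared to $\beta$.
\end{proof}

\begin{lem}\label{lem:long}
There is $\eps_1>0$ such that, if each $\zeta_j$ is $(\eps_1,t_j)$-flat, then $[1,u]$ is mixing for every $u>1$.
\end{lem}
\begin{proof}
Let $\eps_0=\kappa/(4B)$ and choose $\eps_1$ with $(1+C_0B)\eps_1<\eps_0$. By Lemma~\ref{lem:short}, $[B\eps_1,\kappa]$ is mixing. Assume that $[B\eps_1,u]$ is mixing for some $u\geq\kappa$. It suffices to show that $[u-\kappa/4,u+\kappa/3]$ is mixing.

Let $N=\lfloor(u-\kappa/2)t\rfloor$. We claim that the $(\eps_0,t)$-heavy cells of $\mu^{*N}*\zeta_j$ have exponentially small total mass. Otherwise, their mass is $e^{-o(t)}$ along a subsequence, and we condition $x_N$ to lie in them. Then $H_t(x_N)\leq(m-\eps_0)t$ and $H_t(x_0)\geq(m-\eps_1)t-o(t)$. Apply~\eqref{eq:trivial} up to time $\lceil B\eps_1t\rceil$, and Lemma~\ref{lem:monotone} afterwards. We get $H_t(x_N)\geq(m-\eps_1-C_0B\eps_1)t-o(t)$, contrary to the choice of $\eps_1$.

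So $\mu^{*N}*\zeta_j$ is $(\eps_0,t)$-flat up to an exponentially small mass. Lemma~\ref{lem:short} then covers the times from $N+\kappa t/4$ to $N+\kappa t$.
\end{proof}

\subsection{Passing to a finer scale}\label{sec:bootstrap}
Fix $\eps_1$ as in Lemma~\ref{lem:long}, and let $\delta\in(0,1]$. A measure $\zeta$ is \emph{$(\delta,L,t)$-good} if it is $(\eps_1,t)$-flat and
\[
\zeta(B(x,r))\leq e^{Lt}r^\delta\qquad\text{for all } x\in M \text{ and } r>0.
\]

\begin{prop}\label{prop:bootstrap}
For every $\delta\in(0,1]$ and every large enough $L$, there are $c,t_0>0$ with the following property. If $t\geq t_0$ and $\zeta$ is $(\delta,L,t)$-good, then there are an integer $N$ and a $(\delta,L,Lt)$-good measure $\zeta'\leq\mu^{*N}*\zeta$ with $\|\zeta'\|\geq\|\zeta\|-e^{-ct}$.
\end{prop}
\begin{proof}
Let $R=(m+4)/\delta$ and let $K$ be given by Lemma~\ref{lem:transfer}. Note that $K$ only depends on $\delta$. Take any $L\geq3+\ell K$. Put $t'=Lt$ and $N=\lceil t\rceil+\lceil Kt'\rceil$. Define $\zeta'$ by removing the $(\eps_1,t')$-heavy cells from $\mu^{*N}*\zeta$. For large $t$,
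\[
\zeta'(B(x,r))\leq e^{Lt+\ell N}r^\delta\leq e^{(3+\ell K)t'}r^\delta\leq e^{Lt'}r^\delta,
\]
so $\zeta'$ is $(\delta,L,t')$-good.

Suppose that no $c,t_0$ work. Then there are $t_j\to\infty$ and $(\delta,L,t_j)$-good measures $\zeta_j$ for which the removed mass is $e^{-o(t)}$. Condition $x_N$ to lie in the heavy cells. By Lemma~\ref{lem:long}, the subpaths from time $\lceil t\rceil$ to time $N$ are tame and equidistributed. The law of their starting point gives mass at most
\[
e^{o(t)}e^{Lt+\ell\lceil t\rceil}r^\delta\leq e^{3t'}r^\delta
\]
to balls of radius $r$. So $H_{Rt'}(x_{\lceil t\rceil})\geq(\delta R-3)t'=(m+1)t'$. Their endpoint is carried by at most $e^{(m-\eps_1)t'}$ cells of $\cP_{t'}$. This contradicts Lemma~\ref{lem:transfer} at the scales $t'$.
\end{proof}

\section{Equidistribution of infinite orbits: the proof}\label{sec:proof}

\subsection{Overview}
A non-zero finite measure $\zeta$ is \emph{$\delta$-Frostman} if $\zeta(B(x,r))\leq Cr^\delta$ for some $C$ and all $x,r$. We show that $\nuG$ is the only ergodic stationary measure that dominates a Frostman measure (Section~\ref{sec:positive}). We then find such a measure below any non-invariant stationary measure (Section~\ref{sec:stiff}) and below any non-atomic invariant measure (Section~\ref{sec:classification}). Equidistribution is deduced in Section~\ref{sec:finish}.

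\subsection{Stationary measures of positive dimension}\label{sec:positive}
To start iterating Proposition~\ref{prop:bootstrap}, we need a good measure. We build it with a quantitative version of the way Hamiltonian flows are composed in~\cite{BFM}.

\begin{lem}\label{lem:preparation}
Let $\nu$ be a stationary measure that dominates a $\delta$-Frostman measure, with $\delta\leq1$. There is $L$ such that, for every large $t$, some multiple of $\nu$ dominates a $(\delta,L,t)$-good measure of mass at least $3/4$.
\end{lem}
\begin{proof}
A Frostman measure has uncountable support. By Corollary~\ref{cor:countable}, the support contains a point with infinite orbit. By Theorem~\ref{thm:BFM}, finitely many translates of the closure of its $\Gamma$-orbit cover $M$. So this closure has interior, and the $\Gamma$-orbit contains a point $z$ of the open dense set $M_{\rm gen}$. Using~\eqref{eq:domination}, we obtain a $\delta$-Frostman probability measure $\zeta_0\leq C\nu$ carried by an arbitrarily small neighborhood $O$ of $z$.

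Let $\theta_a=k_0\vartheta_a/(2\pi)$, so that $\hat\tau_a^k(y)=\Phi_a^{\pi k\theta_a(y)}(y)$. For each $a\in\cB$, fix an ordering $a_1=a,a_2,\ldots,a_m$ of $\cB$ in which every curve after the first is adjacent to an earlier one. For $x\in O$ and $s\in\R^m$, put
\[
z_0=x,\qquad z_i=\Phi_{a_i}^{s_i}(z_{i-1}).
\]
By Lemma~\ref{lem:curves}(2), we can choose $O$ and a small cube around $0\in\R^m$ with the following properties, for all these orderings and uniformly in $x\in O$.
\begin{itemize}
\item The map $(\theta_a)_{a\in\cB}$ is bi-Lipschitz on $O$.
\item On the cube, $s\mapsto z_m$ is injective with Jacobian bounded away from $0$.
\item For $i\geq2$, one partial derivative of $s\mapsto\theta_{a_i}(z_{i-1})$ is bounded away from $0$ on the cube.
\end{itemize}
So, when $s$ is uniform in the cube, $z_m$ and the numbers $\theta_{a_i}(z_{i-1})$ for $i\geq2$ have bounded densities.

Fix an integer $D\geq(2m+1)/\delta$. Call $\theta\in\R$ \emph{$\eps$-resonant} if $\dist(k\theta,\Z)<\eps^D$ for some $1\leq k\leq1/\eps$. In a bounded interval, the resonant numbers are covered by $O(\eps^{-2})$ intervals of length $2\eps^D$. If $\theta$ is not resonant, Dirichlet's theorem gives $k\leq1/\eps$ with $\eps^D\leq\dist(k\theta,\Z)\leq\eps$. So the numbers $k\theta$ with $0\leq k\leq\eps^{-D-1}$ are $\eps$-dense modulo $1$.

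Let $r=e^{-t}$, and define $r_m=r^2$ and $r_i=r_{i+1}^{D+2}$ for $i<m$. Draw $x$ with law $\zeta_0$ and, independently, $s$ uniformly in the cube. The probability that all the numbers $\theta_a(x)$, $a\in\cB$, are $r_1$-resonant is $O(r_1^{\delta D-2m})=o(1)$. Outside this event, take the first $a$ for which $\theta_a(x)$ is not $r_1$-resonant, and use its ordering. With probability $1-o(1)$, none of the numbers $\theta_{a_i}(z_{i-1})$ is $r_i$-resonant. On that event, choose the smallest integers $0\leq k_i\leq r_i^{-D-1}$ such that $k_i\theta_{a_i}(z_{i-1})$ is within $r_i$ of $s_i/\pi$ modulo $1$. Then $\dist(\hat\tau_{a_i}^{k_i}z_{i-1},z_i)=O(r_i)$. Set
\[
g=\hat\tau_{a_m}^{k_m}\cdots\hat\tau_{a_1}^{k_1}.
\]
By~\eqref{eq:shear}, $\hat\tau_a^{\pm k}$ is $O(1+k)$-Lipschitz. Therefore
\[
\dist(gx,z_m)\leq C\sum_ir_i\prod_{l>i}r_l^{-D-1}=O(r^2).
\]

Let $\zeta$ be the law of $gx$ restricted to this event. Its mass is $1-o(1)$. As $z_m$ has bounded density, $\zeta$ gives mass $O(r^m)$ to balls of radius $r$, so it is $(\eps_1,t)$-flat for large $t$. Moreover, $\zeta\leq\sum_gg\zeta_0$, where the sum runs over at most $r^{-C}$ elements of $\Gamma$ whose inverses are $r^{-C}$-Lipschitz. So $\zeta$ is $(\delta,L,t)$-good for some $L$ independent of $t$. It is dominated by a multiple of $\nu$ by~\eqref{eq:domination}.
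\end{proof}

\begin{prop}\label{prop:frostman}
An ergodic stationary measure $\nu$ that dominates a Frostman measure equals $\nuG$.
\end{prop}
\begin{proof}
Take $L\geq2$ large enough for both Lemma~\ref{lem:preparation} and Proposition~\ref{prop:bootstrap}. Then take $t$ large enough for both, and so that $\sum_{j\geq0}e^{-cL^jt}\leq1/4$. Lemma~\ref{lem:preparation} gives a $(\delta,L,t)$-good measure $\zeta\leq C_1\nu$ of mass at least $3/4$. Iterating Proposition~\ref{prop:bootstrap}, we get $(\delta,L,t_j)$-good measures $\zeta_j$ of mass at least $1/2$, with $t_j=L^jt$. Since $\nu$ is stationary, $\mu^{*i}*\zeta_j\leq C_1\nu$ for all $i$ and $j$, with the same constant $C_1$.

By Lemma~\ref{lem:long}, the average of $\mu^{*i}*\zeta_j/\|\zeta_j\|$ over $i\in[t_j,2t_j]$ converges to $\nuG$. Hence $\nuG\leq2C_1\nu$, and $\nu=\nuG$ by extremality.
\end{proof}

The statement of Proposition~\ref{prop:frostman} is unchanged when $\mu$ is replaced by $(\mu+\delta_{\id})/2$. So it holds for every admissible $\mu$, and we now drop Assumption~\ref{ass:lazy}.

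\subsection{Stationary measures are invariant}\label{sec:stiff}
The next lemma is a simple instance of the relation between Furstenberg entropy and dimension found by Ledrappier~\cite{Led83}.

\begin{lem}\label{lem:noninvariant}
A stationary measure $\nu$ that is not $\Gamma$-invariant dominates a Frostman measure.
\end{lem}
\begin{proof}
Choose $h\in S$ and a continuous function $\varphi$ with $\int\varphi\,d(h\nu)>\int\varphi\,d\nu$. Let $(x_i,g_i)_{i\in\Z}$ be the two-sided stationary random walk: the $g_i$ are independent with law $\mu$, the point $x_i$ has law $\nu$ and is independent of $(g_k)_{k\geq i}$, and $x_{i+1}=g_ix_i$. For $z\in M$, put $z_0=z$ and $z_{-k}=g_{-k}^{-1}z_{-k+1}$, and define
\[
\Lambda_N(z)=\sum_{k=1}^N\big(\mathbf 1_{\{g_{-k}=h\}}-\mu(h)\big)\,\varphi(z_{-k+1}).
\]
For $z=x_0$, this is a Birkhoff sum with mean increment $\mu(h)\big(\int\varphi\,d(h\nu)-\int\varphi\,d\nu\big)>0$. So there are $\beta,N_0>0$ and an event $\Omega$ of positive probability on which $\Lambda_N(x_0)\geq2\beta N$ for all $N\geq N_0$. For a deterministic $z$, on the other hand, $\Lambda_N(z)$ is a martingale with bounded increments. By Azuma's inequality, $\PP(\Lambda_N(z)\geq\beta N)\leq e^{-cN}$.

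By uniform continuity, there is $r_0>0$ such that $\dist(x_0,z)\leq r_0e^{-\ell N}$ implies $|\Lambda_N(x_0)-\Lambda_N(z)|\leq\beta N$. So the law of $x_0$ restricted to $\Omega$ gives mass at most $e^{-cN}$ to every ball of radius $r_0e^{-\ell N}$, for $N\geq N_0$. It is a Frostman measure dominated by $\nu$.
\end{proof}

\begin{cor}\label{cor:stiff}
Every stationary measure is $\Gamma$-invariant.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:noninvariant} and Proposition~\ref{prop:frostman}, a non-invariant ergodic stationary measure would equal $\nuG$, which is invariant. We conclude by ergodic decomposition.
\end{proof}

\subsection{Uniform expansion and classification}\label{sec:classification}
We use Ledrappier's invariance principle~\cite{Led86} in the following form. Let $\nu$ be an ergodic invariant measure and $E$ a measurable invariant subbundle on which all Lyapunov exponents of the random walk are equal. Then every stationary measure on $\PP E$ that projects to $\nu$ is invariant.

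\begin{prop}\label{prop:expansion}
There are $k\geq1$ and $c>0$ such that $\sum_g\mu^{*k}(g)\log|Dg(v)|\geq c$ for every unit vector $v\in TM$.
\end{prop}
\begin{proof}
Otherwise, by compactness, the sum is non-positive at some unit vector $v_k$ for every $k$. Take a limit of the measures $\frac1k\sum_{i<k}\mu^{*i}*\delta_{[v_k]}$, and then a suitable ergodic component. We obtain an ergodic stationary measure $\hat\nu$ on $\PP TM$ for which $\sum_g\mu(g)\log(|Dg(v)|/|v|)$ has non-positive integral. Its projection $\nu$ to $M$ is invariant by Corollary~\ref{cor:stiff}.

Let $E(x)$ be the space of vectors $v\in T_xM$ such that $\limsup\frac1N\log|D(g_{N-1}\cdots g_0)(v)|\leq0$ almost surely. We have $Dg(E(x))\subset E(gx)$ for $g\in S$. Since $S$ generates $\Gamma$ as a semigroup, $E$ is a measurable invariant subbundle. By Birkhoff's theorem, $\hat\nu$ is carried by $\PP E$. By Lemma~\ref{lem:invariant}, $E$ is symplectic, so its Lyapunov exponents add up to $0$. They are non-positive, so they all vanish. The invariance principle shows that $\hat\nu$ is invariant, contrary to Lemma~\ref{lem:invariant}.
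\end{proof}

For small $\delta>0$, Proposition~\ref{prop:expansion} gives $\sum_g\mu^{*k}(g)|Dg(v)|^{-\delta}\leq1-c\delta/2$ on unit vectors. Linearizing near the diagonal, we find $\lambda_0<1$ such that
\begin{equation}\label{eq:margulis}
\sum_g\mu^{*k}(g)\dist(gx,gy)^{-\delta}\leq\lambda_0\dist(x,y)^{-\delta}+C\qquad\text{for all } x\neq y.
\end{equation}

\begin{thm}\label{thm:stationary}
For every admissible $\mu$, an ergodic stationary measure $\nu$ on $M$ is either $\nuG$ or the uniform measure on a finite $\Gamma$-orbit.
\end{thm}
\begin{proof}
By Corollary~\ref{cor:stiff}, $\nu$ is invariant. If it has an atom, it is uniform on a finite orbit. Otherwise, $\nu\otimes\nu$ is an invariant measure that gives no mass to the diagonal. Iterating~\eqref{eq:margulis}, we get for all $R$ and $i$
\[
\int\min(\dist^{-\delta},R)\,d(\nu\otimes\nu)\leq\int\min\Big(\lambda_0^i\dist^{-\delta}+\frac C{1-\lambda_0},R\Big)\,d(\nu\otimes\nu).
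\]
Let $i\to\infty$ and then $R\to\infty$. We find that $\dist^{-\delta}$ is integrable, so $\nu(B(x,r))^2=O(r^\delta)$. Thus $\nu$ is Frostman, and $\nu=\nuG$ by Proposition~\ref{prop:frostman}.
\end{proof}

\subsection{Finishing the proof}\label{sec:finish}

\begin{thm}\label{thm:equidistribution}
Let $\mu$ be admissible and let $\mathcal K\subset M$ be a compact set of points with infinite orbit. Then $\mu^{*N}*\delta_x\to\nuG$ uniformly in $x\in\mathcal K$. For each $x_0\in\mathcal K$, the empirical measures $\frac1N\sum_{i<N}\delta_{x_i}$ of the random walk converge to $\nuG$ almost surely.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:stationary} and Corollary~\ref{cor:countable}, a stationary measure that gives no mass to any finite orbit equals $\nuG$. For a finite $\mcg$-orbit $O$, let $u(x)=\sum_{y\in O}\dist(x,y)^{-\delta}$. By~\eqref{eq:margulis},
\begin{equation}\label{eq:drift}
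P^ku\leq\lambda_0u+C.
\end{equation}
Moreover, each step of the walk changes $\log u$ by a bounded amount.

\begin{claim}
If $N_j\to\infty$ and $y_j\in\mathcal K$, then every limit $\nu$ of $\mu^{*N_j}*\delta_{y_j}$ equals $\nuG$.
\end{claim}
\begin{proofclaim}
By~\eqref{eq:drift}, the functions $P^Nu$ are uniformly bounded on $\mathcal K$. So $u$ is $\nu$-integrable and $\nu(O)=0$ for every finite orbit $O$.

Choose $l\geq1$ with $\id\in S^l$. The measure $\mu^{*l}$ is admissible. Indeed, if $g$ has a spelling in $S$ of length divisible by $l$, then so does $g^{-1}=g^{-1}(gg^{-1})^{l-1}$. So these elements form a subgroup, and each of its cosets meets $S\cup\cdots\cup S^l$.

Write $\mu^{*l}=\beta\delta_{\id}+(1-\beta)\mu'$ with $0<\beta<1$. Binomial laws with $i$ and $i+1$ trials become close in total variation as $i\to\infty$, so $\|\mu^{*(N+l)}-\mu^{*N}\|\to0$. Hence $\nu$ is $\mu^{*l}$-stationary, and Theorem~\ref{thm:stationary} applies to $\mu^{*l}$.
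\end{proofclaim}

\begin{claim}
Almost surely, every limit $\nu$ of the empirical measures equals $\nuG$.
\end{claim}
\begin{proofclaim}
By Breiman's law of large numbers~\cite{Bre}, almost surely every limit is stationary. There are countably many finite orbits, so it suffices to show that $\nu(O)=0$ for a fixed $O$.

For a large integer $R$, let $w=\max(\log u-R,0)$ and $h=P^kw-w$. There are constants $c,C$, independent of $R$, such that $|h|\leq C$ off $O$, such that $h=0$ where $\log u\leq R-C$, and such that $h\leq-c$ where $\log u\geq R+C$. The last bound follows from~\eqref{eq:drift} and Jensen's inequality. The law of large numbers for martingales with bounded increments gives, almost surely,
\[
\sum_{i<N}h(x_i)=\sum_{i<N}\big(w(x_{i+k})-w(x_i)\big)+o(N)\geq-o(N).
\]
Hence $c\,\nu(O)\leq C\,\nu(\{|\log u-R|\leq C\})$. The right side tends to $0$ as $R\to\infty$.
\end{proofclaim}

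The two claims prove the theorem.
\end{proof}

\begin{thebibliography}{BEFR26}

\bibitem[AL25]{AL} G.~Aishwarya and D.~Li, \emph{The Kneser--Poulsen phenomena for entropy}, Int. Math. Res. Not. (2025), no.~12, rnaf140.

\bibitem[B\'en23]{Ben} T.~B\'enard, \emph{Equidistribution of mass for random processes on finite-volume spaces}, Israel J. Math. \textbf{255} (2023).

\bibitem[BH24]{BH} T.~B\'enard and W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint, 2024.

\bibitem[BZ26]{BZ} T.~B\'enard and Z.~Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem[BQ13]{BQ} Y.~Benoist and J.-F.~Quint, \emph{Stationary measures and invariant subsets of homogeneous spaces (III)}, Ann. of Math. \textbf{178} (2013).

\bibitem[BFM24]{BFM} Y.~Bouilly, G.~Faraco, and A.~Maret, \emph{Mapping class group orbit closures for Deroin--Tholozan representations}, arXiv:2411.10269.

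\bibitem[BM26]{BM} Y.~Bouilly and A.~Maret, \emph{Invariant measures for Deroin--Tholozan representations}, arXiv:2605.02823.

\bibitem[BFLM11]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss, and S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Bre60]{Bre} L.~Breiman, \emph{The strong law of large numbers for a class of Markov chains}, Ann. Math. Statist. \textbf{31} (1960).

\bibitem[BrM24]{BrM} S.~Bronstein and A.~Maret, \emph{Tykhyy's conjecture on finite mapping class group orbits}, preprint, 2024.

\bibitem[BEFR25]{BEFR} A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv:2502.14042.

\bibitem[BEFR26]{BEFR2} A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz, \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654.

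\bibitem[BRH17]{BRH} A.~Brown and F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem[Bur91]{Bur} M.~Burger, \emph{Kazhdan constants for $\SL(3,\Z)$}, J. Reine Angew. Math. \textbf{413} (1991).

\bibitem[CD25]{CD} S.~Cantat and R.~Dujardin, \emph{Hyperbolicity for large automorphism groups of projective surfaces}, J. \'Ec. polytech. Math. \textbf{12} (2025).

\bibitem[CDM24]{CDM} S.~Cantat, C.~Dupont, and F.~Martin-Baillon, \emph{Dynamics on Markov surfaces: classification of stationary measures}, arXiv:2404.01721.

\bibitem[CL09]{CL} S.~Cantat and F.~Loray, \emph{Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation}, Ann. Inst. Fourier \textbf{59} (2009).

\bibitem[Chu20]{Chu} P.~N.~Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, preprint, 2020.

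\bibitem[DT19]{DT} B.~Deroin and N.~Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $\PSL(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019).

\bibitem[DD25]{DD} J.~DeWitt and D.~Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv:2503.06855.

\bibitem[Eld13]{Eld} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem[G\'er91]{Ger} P.~G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991).

\bibitem[GX11]{GX} W.~Goldman and E.~Xia, \emph{Ergodicity of mapping class group actions on $\mathrm{SU}(2)$-character varieties}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[HS12]{HS} M.~Hochman and P.~Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. \textbf{175} (2012).

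\bibitem[KLM09]{KLM} M.~Kapovich, B.~Leeb, and J.~Millson, \emph{Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. \textbf{81} (2009).

\bibitem[Led83]{Led83} F.~Ledrappier, \emph{Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires}, C. R. Acad. Sci. Paris \textbf{296} (1983).

\bibitem[Led86]{Led86} F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lyapunov exponents, Lecture Notes in Math. \textbf{1186}, Springer, 1986.

\bibitem[Mar20]{Mar} A.~Maret, \emph{Ergodicity of the mapping class group action on Deroin--Tholozan representations}, arXiv:2012.05775.

\bibitem[PP09]{PP} M.~Payar\'o and D.~Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory \textbf{55} (2009).

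\bibitem[PX05]{PX} J.~Previte and E.~Xia, \emph{Dynamics of the mapping class group on the moduli of a punctured sphere with rational holonomy}, Geom. Dedicata \textbf{112} (2005).

\bibitem[RPD18]{RPD} G.~Reeves, H.~Pfister, and A.~Dytso, \emph{Mutual information as a function of matrix SNR for linear Gaussian channels}, Proc. IEEE Int. Symp. Inform. Theory, 2018.

\end{thebibliography}
\end{document}
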